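# Proof of the Mode-Coupling Exponents of the Mean-Field Kob-Andersen Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perrupato and Rizzo predicted the critical exponents of the Kob-Andersen lattice gas on the Bethe lattice by assuming that histories with two or more changes of the blocking set can be neglected. We prove bounds on the exact persistence function without this assumption. For all connectivities $z$ and facilitation parameters $m$ with a nondegenerate transition, relaxation is at least as slow as predicted. We obtain matching upper bounds for every continuous model ($m=1$, $z\ge3$), and for each $m\ge2$ at every sufficiently large finite $z$. For the continuous models the critical persistence is $t^{-2a+o(1)}$, with $a=0.395\ldots$ For the discontinuous ones the plateau is approached as $t^{-a+o(1)}$, and the $\beta$ and $\alpha$ times diverge with the mode-coupling exponents $1/(2a)$ and $1/(2a)+1/(2b)$. The last result holds for the decay to any level below the plateau.

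## I. INTRODUCTION

Mode-Coupling Theory (MCT) describes the slowing down of a supercooled liquid with very little input. A single number $\lambda$ fixes the power laws on both sides of the plateau and the divergence of two timescales [1]. Simulations indicate that kinetically constrained models on the Bethe lattice follow this scenario, although their equilibrium measure is trivial [2,3]. The standard example with conserved particles is the Kob-Andersen model (KA) [4], whose transition on the Bethe lattice was located by Toninelli, Biroli and Fisher [5].

Perrupato and Rizzo derived the MCT equation and computed $\lambda$, first for the Fredrickson-Andersen spin model [6] and then for KA [7]. They classify the histories of a blocked site by the number of times its set of blocking neighbors switches, and keep those with at most one switch. They also neglect sites that were unblocked but did not move. Both steps are supported by heuristic arguments and simulations. The most recent extension of the theory [8] still assumes the truncation. It notes that a neighbor which blocks twice could in principle contribute as much as the terms that are kept.

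The published rigorous work on relaxation times on trees concerns spin models. It gives a positive spectral gap in the liquid phase [9] and, for an oriented model with a continuous transition, power-law bounds whose exponents do not match [10]. KA has a further difficulty: a particle that leaves a site occupies another one, where it can block further moves.

In this paper we prove the exponents predicted in [7] for all continuous models and for discontinuous models of large connectivity. We prove that they are one-sided bounds in general. The lower bounds turn the one-switch count of [6,7] into an inequality. The upper bounds use no classification of histories. They rest on a variational principle of Thomson type (see, e.g., [11]) and on trial functions that reproduce themselves from one level of the tree to the next.

Section II defines the model and states the results. Section III A proves the lower bounds, and Sec. III B introduces the trial functions. Sections III C, III D and III E give the upper bounds for the $\beta$ regime, the continuous models and the $\alpha$ regime. We conclude in Sec. IV. The trial functions are constructed in the appendices.

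## II. KOB-ANDERSEN MODEL

### A. Definitions and critical exponents

We work on the infinite $z$-regular tree and set $k=z-1$, with $1\le m\le k-1$. A particle jumps at rate one to each empty neighbor, provided that it has at most $m$ occupied neighbors both before and after the jump. The initial state is the reversible product measure $\mu$ of density $\rho$, and $q=1-\rho$. The persistence $\phi(t)$ is the probability that a given site is occupied throughout $[0,t]$.

The MCT equation for the deviation $g(t)$ from the plateau can be written as

$$I[g]-(1-\lambda)g^2+\sigma=0,\qquad I[g](t)=-\int_0^t g'(u)\,[g(t-u)-g(t)]\,du .\tag{1}$$

For $\sigma=0$ it is solved by $t^{-a}$ and by $-t^b$, where $0<a<1/2$, $b>0$ and

$$\lambda=\frac{\Gamma^2(1-a)}{\Gamma(1-2a)}=\frac{\Gamma^2(1+b)}{\Gamma(1+2b)},\qquad \gamma\equiv\frac1{2a}+\frac1{2b}.\tag{2}$$

Both $a$ and $b$ decrease with $\lambda$. We write $a',b',\gamma'$ for the exponents of another value $\lambda'$. The letters $K$ and $\kappa$ denote large and small positive constants, which may change from line to line.

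### B. Cavity equations and main results

A *branch* is a rooted $k$-ary tree whose root has a parent pinned in the occupied or the empty state. No particles are exchanged with the parent. An empty root is *open* if at most $m$ of its children are occupied, and *closed* otherwise.

With an occupied parent, let $Y(t)$ and $B(t)$ be the probabilities that the root is occupied, respectively closed, throughout $[0,t]$. With an empty parent, let $F(t)$ be the probability that it is occupied throughout $[0,t]$. We write $\mathbf P=(Y,B,F)$.

To state the cavity equations of [5], give the $k$ children independent labels. These are either $Y,B,A$, with probabilities $Y,B,1-Y-B$, or $F,\bar F$, with probabilities $F,1-F$. Define three Boolean functions:

- $f_Y=1$ if at least $m$ labels are $Y$, or none is $A$;
- $f_F=1$ if at least $m+1$ labels are $Y$, or none is $A$;
- $f_B=1$ if at least $m+1$ labels are $F$.

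They are increasing for the orders $A<B<Y$ and $\bar F<F$. The cavity equations are

$$P_\nu=\mathcal G_\nu(\mathbf P)\equiv\rho_\nu\,\mathbb E f_\nu,\qquad \rho_Y=\rho_F=\rho,\quad \rho_B=q.\tag{3}$$

The index $\nu=\phi$ will mean the case $\nu=F$ with $z$ children in place of $k$. The critical density $\rho_c$ is the infimum of the densities at which (3) has a nonzero solution. We call $\mathbf P_c$ the largest solution at $\rho_c$, and set $\phi_{plat}=\mathcal G_\phi(\mathbf P_c)$ and $\delta\rho=\rho-\rho_c$.

Put $\hat\nu=Y$ for $\nu=Y,F$, and $\hat\nu=F$ for $\nu=B$. With $j_Y=m-1$ and $j_B=j_F=m$, let

$$D_\nu(\mathbf P)=\rho_\nu\,k(k-1)\binom{k-2}{j_\nu}P_{\hat\nu}^{\,j_\nu}(1-P_{\hat\nu})^{k-2-j_\nu}.\tag{4}$$

For $m\ge2$ all components of $\mathbf P_c$ are positive, and the Jacobian $J$ of $\mathcal G$ at $\mathbf P_c$ is nonnegative and irreducible. Its Perron eigenvalue is one. A larger value would produce a larger solution, and a smaller one would let the solution continue below $\rho_c$. Let $v^l,v^r$ be the positive eigenvectors, with $v^l\cdot v^r=1$. The constants found in [7] are

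$$C_{z,m}=\tfrac12\,v^l\cdot\mathcal G''[v^r,v^r],\qquad D_{z,m}=\sum_\nu v^l_\nu D_\nu(\mathbf P_c)\,(v^r_{\hat\nu})^2,\tag{5}$$

$$\lambda=1+\frac{C_{z,m}}{D_{z,m}},\qquad \sigma=\frac{v^l\cdot\partial_\rho\mathcal G}{D_{z,m}}\,\delta\rho .\tag{6}$$

The coefficient of $\delta\rho$ is positive. Indeed $J_{\nu Y}\ge J_{\nu B}$ gives $v^l_Y\ge v^l_B$, and $F\le Y$ gives $\mathbb Ef_Y\ge\mathbb Ef_B$. We call the transition nondegenerate if $\lambda<1$, as in every case tabulated in [7]. For $m=1$ one has $\rho_c=1/k$, $\mathbf P_c=0$ and $\lambda=1/2$.

For $m\ge2$ and $\rho<\rho_c$, let $\tau_\beta$ be the first time at which $\phi$ falls to $\phi_{plat}$. Let $\tau_\alpha$ be the first time at which it falls to an arbitrary fixed level in $(0,\phi_{plat})$.

**Theorem 1.** *If $m=1$ and $\rho=\rho_c$, then $\phi(t)\ge t^{-2a+o(1)}$ as $t\to\infty$. If $m\ge2$ and the transition is nondegenerate, then*

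$$\phi(t)-\phi_{plat}\ge t^{-a+o(1)},\qquad \tau_\beta\ge|\delta\rho|^{-1/(2a)+o(1)},\qquad \tau_\alpha\ge|\delta\rho|^{-\gamma+o(1)}.\tag{7}$$

*The first bound holds at $\rho_c$ as $t\to\infty$, and the other two as $\rho\uparrow\rho_c$.*

**Theorem 2.** *For $m=1$ and every $z\ge3$, the bound of Theorem 1 is an equality. For each $m\ge2$ there is $z_0(m)$ such that, for every $z\ge z_0(m)$, the transition is nondegenerate and the three bounds (7) are equalities.*

No limit $z\to\infty$ is taken in Theorem 2. The exponents are those of Eq. (6) at the given $z$.

## III. DYNAMICAL BOUNDS

### A. Blocked histories and lower bounds

**Lemma 1.** *We have $\mathbf P(t)\ge\mathcal G(\mathbf P(t))$ and $\phi(t)\ge\mathcal G_\phi(\mathbf P(t))$. Moreover, let $\underline{\mathbf P}\le\mathbf P$ be smooth and decreasing on $[0,t]$, with components that vary by at most $\omega$. With $\boldsymbol\Delta=\mathbf P(t)-\underline{\mathbf P}(t)$,*

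$$P_\nu(t)\ge\mathcal G_\nu(\mathbf P(t))+\big[D_\nu(\mathbf P(t))-K\omega\big]\,I[\underline P_{\hat\nu}](t)-K\omega|\boldsymbol\Delta| .\tag{8}$$

*Proof.* We treat $\nu=Y$; the other cases are the same. Until the root particle jumps, the subtrees evolve as independent stationary branches. Label a child $Y$ or $B$ if it is occupied or closed throughout $[0,t]$, and $A$ otherwise. If $f_Y=1$ the particle cannot jump. This gives the first claim.

For a child not labelled $Y$, let $t^+$ and $t^-$ be the lengths of the initial and final intervals of $[0,t]$ during which it is occupied. Then $t^++t^-\le t$. The event that a child is of this kind and has $t^\pm>u$ has probability $Y(u)-Y(t)$. Shorten $t^\pm$ by a quantile transformation so that this probability becomes $[\underline Y(u)-Y(t)]_+$. Each shortened time is nonzero with probability at most $\omega$.

For an ordered pair $(i,j)$ of children, consider the following event. Exactly $m-1$ children are labelled $Y$, the pair is not among them and has $t_i^++t_j^->t$, and the remaining children have $t^+=t^-=0$. At least $m$ children are then occupied at all times. Also $f_Y=0$, since $i$ has label $A$.

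Events with different unordered pairs are disjoint. So are the events for $(i,j)$ and $(j,i)$, which together would give $t_i^++t_i^-+t_j^++t_j^->2t$. Finally, the law of a nonzero shortened time is $-d\underline Y$ with a mass of at most $\Delta_Y$ removed. Hence the probability of $t_i^++t_j^->t$ lies between $I[\underline Y]-2\omega\Delta_Y$ and $I[\underline Y]$. Summing over the pairs gives (8). ∎

*Proof of Theorem 1.* Let $m\ge2$. Fix $0<\lambda'<\lambda$, put $\theta=(\lambda-\lambda')/3$, and define

$$g=X-Z,\qquad X=\epsilon\,(1+t/t_0)^{-a'},\qquad Z=\epsilon\,(t/t_1)^{b'},\qquad t\le t_1.\tag{9}$$

At $\rho_c$ take $t_1=\infty$. Below $\rho_c$ choose $t_1$ so that $X$ and $Z$ cross at height $(|\sigma|/\theta)^{1/2}$. Then $|\sigma|\le\theta(X^2+Z^2)$. The crossing time is of order $|\sigma|^{-1/(2a')}$, and $t_1$ is of order $|\sigma|^{-\gamma'}$.

The cross terms of the quadratic functional $I$ are nonnegative on decreasing functions, so $I[g]\ge I[X]+I[-Z]$. By rescaling and Fatou's lemma, there is $L$, independent of $\epsilon$ and $t_0$, such that $I[g]\ge(1-\lambda+2\theta)(X^2+Z^2)$ for $t\ge Lt_0$. At those times

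$$I[g]-(1-\lambda)g^2+\sigma\ge\kappa I[g],\qquad g^2+|\delta\rho|\le KI[g],\qquad I[g]\le4\epsilon^2.\tag{10}$$

We claim that $\mathbf P>\underline{\mathbf P}\equiv\mathbf P_c+g\,v^r$ on $[0,t_1]$ if $\epsilon$ and $t_0$ are small. This holds for $t\le Lt_0$, because $\mathbf P(0)>\mathbf P_c$ and the jump rates are bounded.

At a first contact time, $\boldsymbol\Delta\ge0$ has a zero component. The monotonicity of $\mathcal G$ and the bound $\mathbf P\ge\mathcal G(\mathbf P)$ give $\Delta_\nu\ge\kappa\Delta_{\nu'}-KI[g]$ whenever $J_{\nu\nu'}>0$. By irreducibility, $|\boldsymbol\Delta|\le KI[g]$. Now expand (8) around $\mathbf P_c$ and project on $v^l$. The linear terms cancel and leave

$$0\ge D_{z,m}\big(I[g]-(1-\lambda)g^2+\sigma\big)-K\epsilon\, I[g].$$

For small $\epsilon$ this contradicts (10), which proves the claim.

It follows that $\phi\ge\mathcal G_\phi(\underline{\mathbf P})\ge\phi_{plat}+\kappa X-KZ$ on $[0,t_1]$. Since $\epsilon$ and $\lambda-\lambda'$ can be arbitrarily small, (7) follows.

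For $m=1$ apply the same argument to $Y$ alone, using $\mathcal G_Y\ge Y-\frac{k-1}2Y^2$ and $D_Y(0)=k-1$. It gives $Y\ge X$, and $\phi\ge\rho Y^2$ completes the proof. ∎

### B. Trial functions

We use the time average $\bar c(s)=s\int_0^\infty e^{-st}c(t)\,dt$. For convex $c$, Jensen's inequality gives $c(1/s)\le\bar c(s)$. This applies to $\phi$ and to all autocorrelations, which by reversibility are positive superpositions of exponentials.

Let $\|\cdot\|$ be the norm of $L^2(\mu)$. For a reversible dynamics with generator $-H$ and Dirichlet form $\mathcal E$, define

$$\|h\|_s^2\equiv\overline{\langle h,e^{-tH}h\rangle}=\sup_u\Big\{2\langle h,u\rangle-\|u\|^2-\mathcal E(u)/s\Big\},\tag{11}$$

with scalar product $\langle\cdot,\cdot\rangle_s$. This norm increases when moves are suppressed. For independent systems, $\|h\otimes h'\|_s\le\|h\|_s\|h'\|$.

We call $w$ a *current* of size $K$ if $|\langle w,u\rangle|\le K\mathcal E(u)^{1/2}$ for all $u$. It is the divergence of a probability flow of finite dissipation. A current has zero mean, satisfies $\|w\|_s\le K\sqrt s$, and remains a current when tensored with an $L^2$ function. We write $h\simeq h'$ if $h-h'$ is a current.

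Let $\eta$ be the occupation of the root. The Dirichlet form splits into three parts: moves in the subtrees when $\eta=1$, moves in the subtrees when $\eta=0$, and jumps between the root and its children. If $w$ is a current for the third part alone, splitting the supremum in (11) gives

$$\|\eta h_1+(1-\eta)h_0+w\|_s^2\le\rho\|h_1\|_s^2+q\|h_0\|_s^2+Ks .\tag{12}$$

Here $h_1$ and $h_0$ are functions of the subtrees, which evolve with an occupied and an empty parent respectively.

A *trial* is a triple $\chi=(\chi_Y,\chi_B,\chi_F)$ of $L^2$ functions on a branch, of any sign, with two properties:

- $\chi_A\equiv1-\chi_Y-\chi_B$ vanishes unless the root is open;
- $\chi_B$ and $\chi_{\bar F}\equiv1-\chi_F$ vanish when the root is occupied.

Norms and currents refer to an occupied parent for the components $Y,B$, and to an empty parent for $F$. Summing over label sequences $\ell$, we define

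$$R_\nu[\chi]=\sum_\ell f_\nu(\ell)\,\chi_{\ell_1}\otimes\cdots\otimes\chi_{\ell_k},\qquad n_\nu(t)=\rho_\nu\langle R_\nu,e^{-tH}R_\nu\rangle .\tag{13}$$

Call a configuration of the $k$ branches *blocking* if $f_\nu=1$ for the labels read from the current states of their roots. Since $f_\nu$ is increasing, $R_\nu=1$ on blocking configurations for every trial.

The triple $\chi^\circ=(\eta R_Y,(1-\eta)R_B,\eta R_F)$ lives one level higher, and its mean is $\mathbf p=\mathcal G(\mu(\chi))$. To turn it into a trial we push the root particle to an open child. For $h$ supported on empty roots, define $h^+$, supported on occupied roots, by $h^+(1,\cdot)=(q/\rho)\,h(0,\cdot)$. Then $\mu(h^+)=\mu(h)$ and $\|h^+\|^2=(q/\rho)\|h\|^2$. With $N_A(\ell)$ the number of labels $A$, let

$$U_\nu=\sum_{\ell:\,f_\nu(\ell)=0}\frac1{N_A(\ell)}\sum_{i:\,\ell_i=A}\chi_{\ell_1}\otimes\cdots\otimes\chi_{\ell_i}^+\otimes\cdots\otimes\chi_{\ell_k},\tag{14}$$

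$$\mathcal T\chi=\Big(\eta-\tfrac\rho q(1-\eta)U_Y,\ \ (1-\eta)R_B,\ \ \eta-\tfrac\rho q(1-\eta)U_F\Big).\tag{15}$$

Both $U_Y$ and $1-R_B$ vanish if more than $m$ children are occupied, so $\mathcal T\chi$ is a trial. On the support of a term with $f_\nu(\ell)=0$, the root particle is allowed to jump to every child labelled $A$. Therefore $\eta(1-R_\nu)-\frac\rho q(1-\eta)U_\nu$ is a current carried by the jumps of the root, and $\mathcal T\chi\simeq\chi^\circ$.

Next we estimate $R_\nu[\chi^\circ]$ by suppressing the jumps at the root of each of its branches. The autocorrelation of $\chi^\circ_\nu$ becomes $n_\nu(t)$, and the correlation between $\chi^\circ_Y$ and $\chi^\circ_B$ vanishes. The correlation matrix of $(\chi^\circ_Y,\chi^\circ_B,\chi^\circ_A)$ is therefore

$$M=\mathrm{diag}(p_Y,p_B,p_A)+\sum_{\ell=Y,B}(n_\ell-p_\ell)(\mathbf e_\ell-\mathbf e_A)(\mathbf e_\ell-\mathbf e_A)^\top,$$

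where the $\mathbf e_\ell$ are unit vectors. The same form holds for the labels $F,\bar F$. Thus

$$\rho_\nu\|R_\nu[\chi^\circ]\|_s^2\le\overline{Q_\nu(\mathbf p,\mathbf n)},\qquad Q_\nu\equiv\rho_\nu\,f_\nu^\top M^{\otimes k}f_\nu .\tag{16}$$

The matrix $M$ is positive semidefinite. Hence $Q_\nu$ can only grow if $\mathbf n(t)$ is replaced by an upper bound.

Let $\nabla_\ell$ be the difference produced by changing one label from $A$ (or $\bar F$) to $\ell$. In the expansion of $Q_\nu$ in $\mathbf n-\mathbf p$, the first two orders involve $\mathbb E(\nabla_\ell f_\nu)^2$ and $\mathbb E(\nabla_\ell\nabla_{\ell'}f_\nu)^2$, with the two differences acting on distinct children. The Taylor expansion of $\mathcal G_\nu$ has the same terms without the squares. Now $(\nabla f)^2=\nabla f$ and

$$(\nabla\nabla f)^2=\nabla\nabla f+2\cdot\mathbb 1\{\nabla\nabla f=-1\}.$$

The value $-1$ occurs exactly when $\ell=\ell'=\hat\nu$ and $j_\nu$ of the other labels equal $\hat\nu$. Consequently

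$$Q_\nu(\mathbf p,\mathbf n)=\mathcal G_\nu(\mathbf n)+D_\nu(\mathbf p)\,(n_{\hat\nu}-p_{\hat\nu})^2+O(|\mathbf n-\mathbf p|^3).\tag{17}$$

The one-switch coefficient of (8) has reappeared, this time in an upper bound.

Finally, $\bar\phi$ is the supremum (11) for $h=1$, restricted to functions $u$ that vanish when the given site is empty. So $\bar\phi\le\|h\|_s^2$ for any $h$ equal to one when the site is occupied. Choosing $h=\eta-\frac\rho q(1-\eta)U_\phi$ and using (12) gives $\bar\phi\le\rho\|R_\phi\|_s^2+Ks$ for every trial. Together with $\mathcal T\chi\simeq\chi^\circ$ and (16), this yields

$$\overline{\mathbf n[\mathcal T\chi]}\le\overline{\mathbf Q(\mathbf p,\mathbf n[\chi])}+K\sqrt s,\qquad \bar\phi\le\overline{Q_\phi(\mathbf p,\mathbf n[\chi])}+K\sqrt s,\tag{18}$$

for $s\le1$. The constant $K$ is uniform over bounded sets of trials.

### C. Upper bounds in the $\beta$ regime

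Bootstrap percolation [5] defines a decreasing sequence of indicator functions:

$$e^{(0)}_Y=e^{(0)}_F=\eta,\qquad e_B^{(n)}=(1-\eta)R_B[e_F^{(n)}],\qquad e_{Y,F}^{(n+1)}=\eta R_{Y,F}[e^{(n)}].\tag{19}$$

Their means converge to the largest solution of (3). Each $R_\nu[e^{(n)}]$ is the indicator of a set of blocking configurations. The following result is proved in Apps. A and B.

**Proposition 1.** *Let $m\ge2$ and $z\ge z_0(m)$. Then $\lambda<1$, $a<1/3$ and $b<1$, and the only solutions of (3) at $\rho_c$ are $0$ and $\mathbf P_c$. For small $|x|$ and $|\delta\rho|$ there are trials $\chi^x$ with the following properties.*

*(a) $\|\chi^0\|\le K$, $\|\chi^x-\chi^0\|\le K|x|$, and $\mu(\chi^x)=\mathbf P_c+xv^r+O(x^2+|\delta\rho|)$.*

*(b) Within $L^2$ distance $K(x^2+|\delta\rho|)$ of $\chi^x$ there is a trial that differs from $(\chi^x)^\circ$ by currents of bounded size.*

*(c) For every $\epsilon>0$ there is $n$ such that $\|\chi^0-e^{(n)}\|_s\le\epsilon$ when $s$ and $|\delta\rho|$ are small enough.*

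We also need a comparison principle. Let $\mathcal C$ be the closure, in $L^2(e^{-st}dt)$, of the functions equal to a constant plus a positive superposition of decaying exponentials. It contains $t^{-a'}$ for $0<a'<1/2$ and $-t^{b'}$ for $0<b'<1$.

**Lemma 2.** *If $c,g\in\mathcal C$ and $\bar c\le\bar g$ on $[s,\infty)$, with equality at $s$, then $\overline{c^2}(s)\le\overline{g^2}(s)$.*

*Proof.* The function $g-c$ is orthogonal to constants. It has a nonnegative scalar product with every $e^{-\omega t}$, $\omega\ge0$, and hence with $g+c$. ∎

Write $\mathbf n^x=\mathbf P_c+\mathbf c^x$ and $\mathbf p^x$ for the quantities attached to $\chi^x$, and set $\mathbf c=\mathbf c^0$ and $R^x=R_\nu[\chi^x]$. By (b), $R_\nu[(\chi^x)^\circ]=R^x+w+h$. Here $w$ is a current of bounded size, while $h$ vanishes on blocking configurations and has norm $O(x^2+|\delta\rho|)$. Then (16) gives the closed inequality

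$$\bar n^x_\nu\le\overline{Q_\nu(\mathbf p^x,\mathbf n^x)}+2|\langle R^x,w\rangle_s|+2|\langle R^x,h\rangle_s| .\tag{20}$$

The last two terms are at most $K(\sqrt s+x^2+|\delta\rho|)$.

Let $\rho\le\rho_c$. Fix $\lambda'\in(\lambda,1)$ and put $\theta=1-\lambda/\lambda'$. Let $g$ be the combination of $t^{-a'}$ and $-t^{b'}$ with

$$\bar g=X-Z,\qquad X=\epsilon\,(s/s_0)^{a'},\qquad Z=\epsilon\,(s_1/s)^{b'}.\tag{21}$$

Choose $s_1$ so that $X$ and $Z$ cross at height $X_*=(\theta|\sigma|/2)^{1/2}$; at $\rho_c$ take $s_1=0$. Let $S=\max(X,Z)$. Since $\min(X,Z)\le X_*\le S$ and $\lambda'\overline{g^2}\le X^2+Z^2$,

$$\bar g^2-\lambda\overline{g^2}-\sigma\ \ge\ \theta S^2-2SX_*+2X_*^2/\theta\ \ge\ \theta S^2/2 .\tag{22}$$

**Proposition 2.** *For small $\epsilon$ there is $s_0\le\epsilon^4$ such that, for all small $|\delta\rho|$, $\bar{\mathbf c}(s)<\bar g(s)\,v^r$ for every positive $s\ge s_1$.*

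*Proof.* By (c), $\limsup\bar{\mathbf c}\le0$ as $s,\delta\rho\to0$. Also $\mathbf c$ is bounded. So for each $\epsilon$ we can fix $s_0\le\epsilon^4$ such that the claim holds for $s\ge s_0$ when $|\delta\rho|$ is small.

Suppose the claim fails along a sequence with $\epsilon\to0$ and $\delta\rho\to0$. Let $s$ be the largest point at which equality holds in some component. At this point $S\le\epsilon$ and $|\delta\rho|=O(S^2)$. Moreover $s=o(S^3)$, because $a'<1/3$.

*Step 1: a priori bounds.* By Jensen's inequality and monotonicity,

$$c_\nu(t)\le v^r_\nu X\,(st)^{-a'}\quad(st\le1),\qquad c_\nu(t)\le\bar c_\nu(s)\le v^r_\nu(X-Z)\quad(st\ge1).\tag{23}$$

Insert these bounds into (20) with $x=0$, and use (17). For any fixed $L$ we get

$$\bar c_\nu\le KS+e^{-1}J_{\nu\nu'}\max(\bar c_{\nu'},-LS)+o(S),$$

with $K$ independent of $L$. Thus a lower bound of order $-S$ passes from $\bar c_\nu$ to $\bar c_{\nu'}$ whenever $J_{\nu\nu'}>0$. Starting from the component in contact, irreducibility gives $\bar{\mathbf c}(s)=O(S)$. With (23) this implies $\mathbf c(1/s)=O(S)$. By convexity,

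$$|\mathbf c(t)|\le KS\,[(st)^{-a'}+st]\qquad\text{for all }t.\tag{24}$$

*Step 2: alignment.* Measure times in units of $1/s$ and deviations in units of $S$. By monotonicity and (24), a subsequence of the functions $\mathbf c$ converges pointwise and in $L^2(e^{-t}dt)$. We may assume that the rescaled $g$ and $\sigma/S^2$ converge too.

Apply (20), with $x=0$, at any fixed multiple of $s$. In the limit it gives $\bar{\mathbf c}\le J\bar{\mathbf c}$. Multiplying by the positive vector $v^l$ shows that this is an equality. By uniqueness of Laplace transforms, the limit has the form $c(t)v^r$, with $c\in\mathcal C$.

*Step 3: the error terms.* By (c), there are sets $E$ of blocking configurations with $\|R^0-\mathbb 1_E\|_s\to0$ along the sequence. Both $\mu(E)$ and $\|R^0\|_s^2$ tend to $P_{c,\nu}/\rho_\nu$. Hence

$$\overline{\|e^{-tH}R^0-\mathbb 1_E\|^2}\le\mu(E)-\|R^0\|_s^2+2\langle R^0,R^0-\mathbb 1_E\rangle_s\to0 .$$

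So $\overline{\langle R^0,e^{-tH}h'\rangle^2}=o(\|h'\|^2)$ for every $h'$ that vanishes on blocking configurations.

Take $x=\bar g(s)=O(S)$. The choice $h'=R^x-R^0$ gives $\overline{|\mathbf c^x-\mathbf c|^2}=o(S^2)$. The choice $h'=h$ gives $\langle R^x,h\rangle_s=o(S^2)$.

For the current, put $u=s(s+H)^{-1}R^x$. By the spectral theorem,

$$\rho_\nu\,\mathcal E(u)=s^2\partial_s\bar n^x_\nu=s\,\overline{(1-st)\,c^x_\nu}=O(sS).$$

Therefore $\langle R^x,w\rangle_s=\langle u,w\rangle=O(\sqrt{sS})=o(S^2)$.

*Step 4: the MCT inequality.* Project (20) on $v^l$ and use (17). The linear terms cancel exactly. Dividing by $S^2$ and passing to the limit, where $x=\bar c$, we obtain

$$0\le C_{z,m}\overline{c^2}+D_{z,m}\big[\sigma+\overline{(c-\bar c)^2}\big],\qquad\text{that is,}\qquad \bar c^2-\lambda\overline{c^2}\le\sigma .\tag{25}$$

This is the time average of (1), as an inequality. At the contact point $\bar c=\bar g$, and Lemma 2 gives $\overline{c^2}\le\overline{g^2}$. So (25) contradicts (22). ∎

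The bounds (23) now hold for every $s\in[s_1,s_0]$. Inserting them into the second inequality of (18) gives

$$\phi(1/s)\le\bar\phi(s)\le\phi_{plat}+KX-\kappa Z .\tag{26}$$

At $\rho_c$ this reads $\phi(t)-\phi_{plat}=O(t^{-a'})$. Below $\rho_c$, $X$ and $Z$ cross at $s\propto|\sigma|^{1/(2a')}$, so $\tau_\beta=O(|\sigma|^{-1/(2a')})$. Letting $\lambda'\downarrow\lambda$ proves the first two equalities in (7).

### D. Continuous models

Let $m=1$ and $\rho=1/k$. Given $\psi$ of mean one supported on open roots, set $\chi_Y=1-\psi$ and $\chi_B=0$. These determine $U_Y$ and $U_F$. We complete the trial with $\chi_F=\eta-\frac\rho q(1-\eta)U_F$. Appendix C shows that the branch dynamics is ergodic, and that $\psi\in L^2$ can be chosen so that

$$\psi=(1-\eta)\Big[1-R_B+\tfrac\rho qU_Y+w\Big],\tag{27}$$

where $w$ is a current for $k$ branches with an empty parent.

Let $c(t)$ and $c_F(t)$ be the autocorrelations of $\chi_Y$ and $\chi_F$. Both $\chi_Y$ and $\chi_F$ have mean zero, so $c$ and $c_F$ decrease to zero. We write $\mathcal R$ for any quantity that, for every $\epsilon>0$, is bounded by $\epsilon\overline{c^2}+K_\epsilon s$ at small $s$. For example, $\overline{c^3}=\mathcal R$.

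Each term of $R_F$ and of $R_\phi$ has at least two factors $\chi_Y$. By (12),

$$\bar c_F\le K(\overline{c^2}+s),\qquad \bar\phi\le K(\overline{c^2}+s).\tag{28}$$

In the same way $\|R_B\|_s^2\le K\overline{c_F^2}=\mathcal R$.

Define

$$\Lambda=\overline{(1+c)^k}-1=k\bar c+\binom k2\overline{c^2}+\mathcal R,\qquad \xi=\frac1{1+\Lambda},\qquad \xi'=q+\rho\xi .$$

Equation (27) gives the identity

$$1-\xi'\psi=\eta\,(1-\xi\psi^{\otimes k})+(1-\eta)\big[(1-\xi')(1-U_Y)+\xi'(R_B-w)\big]+\xi\Big[\eta\,\psi^{\otimes k}-\tfrac\rho q(1-\eta)U_Y\Big].$$

The last bracket is a current carried by the jumps of the root, so (12) applies. The squared norm of the left side is at least $\bar c/(1+\bar c)$, which is its minimum over $\xi'$. The first term on the right contributes $\rho\Lambda/(1+\Lambda)$. The second contributes $\mathcal R$, because $1-\xi'=O(\bar c)$ and $\|1-U_Y\|_s\to0$ by ergodicity. Therefore

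$$\frac{\bar c}{1+\bar c}\le\frac1k\,\frac{\Lambda}{1+\Lambda}+\mathcal R,\qquad\text{that is,}\qquad \bar c^2\le\tfrac12\overline{c^2}+\mathcal R .\tag{29}$$

Fix $\lambda'\in(1/2,1)$. We claim that $\bar c(s)<Ls^{a'}$ for all $s$ if $L$ is large. Otherwise there is a largest contact point, and it tends to zero as $L$ grows. There Lemma 2 gives $\overline{c^2}\le\bar c^2/\lambda'$. Then (29) implies $\kappa L^2s^{2a'}\le Ks$, which is impossible since $2a'<1$.

Hence $c(t)\le Lt^{-a'}$, and (28) gives $\phi(t)=O(t^{-2a'})$. This proves Theorem 2 for $m=1$.

### E. $\alpha$ regime

We return to $m\ge2$ and keep $\epsilon$ and $s_0$ fixed, so that $s_1\propto|\sigma|^{\gamma'}$. We show that $\phi(t)\to0$ in the limit

$$\rho\uparrow\rho_c,\qquad s_1t\to\infty .\tag{30}$$

Call a bounded family of trials *relaxed* if $\mathbf n(t)\le\mathbf p+o(1)$ in this limit. Proposition 2 at $s=s_1$ gives $\mathbf c(t)\le-\epsilon v^r/2$ for $t\ge1/s_1$. By (a), $\chi^x$ is therefore relaxed for any sufficiently small fixed $x<0$.

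Suppose $\chi$ is relaxed. Use (18) at $s=1/t$, together with the monotonicity of $\mathbf Q$ and the identity $\mathbf Q(\mathbf p,\mathbf p)=\mathcal G(\mathbf p)$. It follows that $\mathcal T\chi$ is relaxed and that $\phi(t)\le\mathcal G_\phi(\mathbf p)+o(1)$. By iteration,

$$\limsup\phi(t)\le\mathcal G_\phi\big(\mathcal G^N(\mathbf p^x)\big)$$

for every $N$, with the right side evaluated at $\rho_c$.

Choose $\mathbf u$ with $(J-1)\mathbf u+\frac18\mathcal G''[v^r,v^r]=\frac14C_{z,m}v^r$. This is solvable, because both sides have the same projection on $v^l$. Put $\mathbf p_*=\mathbf P_c+\frac x2v^r+x^2\mathbf u$. Since $C_{z,m}<0$, for small $x<0$ we have $\mathbf p^x\le\mathbf p_*<\mathbf P_c$ and $\mathcal G(\mathbf p_*)\le\mathbf p_*$.

The iterates of $\mathbf p_*$ thus decrease to a solution of (3) below $\mathbf P_c$. By Proposition 1 this solution is zero. So $\phi(t)\to0$ in the limit (30), and $\tau_\alpha=O(|\sigma|^{-\gamma'})$ at every level. Letting $\lambda'\downarrow\lambda$ completes the proof of Theorem 2. ∎

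## IV. CONCLUSIONS

We have bounded the persistence of KA on the Bethe lattice from both sides. A count of one-switch histories gives the MCT equation as an inequality in one direction. A variational estimate gives it in the other direction, with the same $\lambda$. Wherever Theorem 2 applies, neither the histories discarded in [7] nor the conservation of particles can change the exponents. The variational method also controls the time of the full $\alpha$ relaxation, where the expansion around the plateau no longer holds.

Two questions remain open. First, for $m\ge2$ and $z<z_0(m)$ we have only the lower bounds. We have not computed $z_0(m)$, so we do not claim the upper bounds for the discontinuous cases simulated in [7]. Large $z$ is used only in Proposition 1. Second, our bounds determine exponents. They do not establish the amplitudes or the collapse onto the MCT master functions.

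## APPENDIX A: CAVITY EQUATIONS AT LARGE CONNECTIVITY

In this appendix and the next, $m\ge2$ is fixed and $k$ is large. Constants depend only on $m$ unless we say otherwise.

A binomial variable of mean $m$ is at least $m$ with probability at least $1/2$. So at $\rho=2m/k$ we have $\mathcal G(m/k,0,0)\ge(m/k,0,0)$, which gives $\rho_c\le2m/k$. For $F\le\rho\le3m/k$ we have $\mathcal G_B\le1-\kappa$. The terms of (3) due to the event "no label is $A$" are then exponentially small in $k$, together with their derivatives.

We can therefore eliminate $B$ and $F$. With $y=kY$, Eq. (3) becomes

$$y=k\rho\,\Pi(y),\qquad \Pi(y)=e^{-y}\sum_{j\ge m}\frac{y^j}{j!},$$

up to corrections that vanish with their first two derivatives as $k\to\infty$. This is the equation for the core of a random graph [12].

The sign of $\Pi''$ is that of $m-1-y$. Hence a line through the origin is tangent to $\Pi$ at exactly one positive point $y_c$, and $y_c>m-1$, so that $\Pi''(y_c)<0$. It follows that $k\rho_c$ tends to a positive constant, that $0$ and $\mathbf P_c$ are the only solutions at $\rho_c$ for large $k$, and that

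$$\lambda\to1+\frac{\Pi''(y_c)}{2\Pi'(y_c)}=\frac12+\frac{m-1}{2y_c}<1 .$$

The tangency condition reads $\sum_{j\ge0}y_c^j\,m!/(m+j)!=m$. At $y=2m-2$ the first $m-1$ terms of this sum are each at least one, and the next two are at least $2/3$ and $1/3$. Thus $y_c<2m-2$, and $\lambda>3/4$ for large $k$. Since $\Gamma^2(2/3)/\Gamma(1/3)=0.684\ldots$, we get $a<1/3$. Since $\lambda>1/2$, we get $b<1$.

## APPENDIX B: SELF-CONSISTENT TRIAL FUNCTIONS

We parametrize trials by pairs $W=(W_Y,W_F)$ of functions of $k$ branches, where $W_Y$ vanishes if more than $m$ roots are occupied:

$$\chi_{Y,F}=\eta-\tfrac\rho q(1-\eta)W_{Y,F},\qquad \chi_B=(1-\eta)R_B[\chi_F].$$

In order to use Cauchy's estimates we allow complex $W$, with $\|W\|\le2k^{1/4}$ and $|\mu(W)|\le2$.

*Bound on $\chi_B$.* The functions $\chi_Y,\chi_F$ are bounded in the norm $|h|_*=\sqrt k\,\|h\|+k|\mu(h)|$. The function $1-R_B$ is the sum of the coefficients of $\zeta^0,\dots,\zeta^m$ in $[1+(\zeta-1)\chi_F]^{\otimes k}$. On $|\zeta|=1$ each factor has squared norm at most $1+K/k$. So the polynomial map $\chi_F\mapsto R_B$ is bounded on $|\cdot|_*$-bounded sets, uniformly in $k$. By Cauchy's estimate it is also Lipschitz there. For two admissible pairs $W,W'$,

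$$\|\chi_B\|\le K,\qquad \|\chi_B-\chi_B'\|\le K\big(k^{-1/4}+|\mu(W-W')|\big).\tag{B1}$$

*Bound on the push.* The function (14) can be exponentially large in $k$, because $\|\chi_B\|$ can exceed one. We correct this by letting the branches that do not receive the particle relax. Let $w$ be a current that vanishes on occupied roots and satisfies

$$\|\chi_B-w\|\le1-\kappa_0 .\tag{B2}$$

With $h=\zeta\chi_Y+\chi_B+y\chi_A-(1-y)w$, and $[\zeta^l]$ denoting a coefficient, define

$$\tilde U_\nu=\sum_{l\le j_\nu}[\zeta^l]\int_0^1dy\sum_{i=1}^kh^{\otimes(i-1)}\otimes\chi_A^+\otimes h^{\otimes(k-i)},\qquad \nu=Y,F.$$

For $w=0$ this is (14), since the integral produces $1/N_A$. Terms that contain $w$ are currents, so $\tilde U_\nu\simeq U_\nu$. Also $h=\zeta$ on occupied roots, so $\tilde U_Y$ has the required support.

Write $h=[y+(\zeta-y)\chi_Y]+(1-y)(\chi_B-w)$. On $|\zeta|=1$ the bracket has squared norm at most $y^2+K/k$. For large $k$ this gives $\|h\|\le1-\kappa_0(1-y)/2+K/k$. Moreover $\|\chi_A^+\|^2\le Kk$ and $|\langle\chi_A^+,h\rangle|=|\mu(\chi_A)|\le K$. The squared norm of the sum over $i$ is thus at most

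$$k\|\chi_A^+\|^2\|h\|^{2k-2}+k^2|\mu(\chi_A)|^2\|h\|^{2k-4}\le Kk^2e^{-\kappa k(1-y)} .$$

Taking the square root and integrating over $y$,

$$\|\tilde U\|\le K .\tag{B3}$$

*Choice of the current.* Fix $\kappa_0$ so that $\|e_B^{(0)}\|\le1-2\kappa_0$. Start from $W^{(0)}=0$, which gives $\chi^{(0)}=e^{(0)}$. Define $W^{(n+1)}=\tilde U$ using $w_n=\chi_B^{(n)}-e_B^{(n)}$.

By induction, $\chi^{(n)}\simeq e^{(n)}$. Indeed this makes $w_n$ a current that obeys (B2), and then

$$\chi_{Y,F}^{(n+1)}\simeq\eta R_{Y,F}[\chi^{(n)}]\simeq e_{Y,F}^{(n+1)} .$$

The relation for $B$ follows from the one for $F$. By (B3) all the $W^{(n)}$ are admissible. For fixed $k$ and $n$, the sizes of these currents are bounded for $\rho$ near $\rho_c$.

At $\rho_c$ the means $\pi_n=\mu(W^{(n)})$ converge to $\pi_c=(1-Y_c/\rho_c,\,1-F_c/\rho_c)$. Fix a small $\epsilon_1$ independent of $k$, and choose $n_0$ such that $|\pi_n-\pi_c|\le\epsilon_1/2$ at $\rho_c$ for $n\ge n_0$. From step $n_0$ onward we keep $w=w_{n_0}$. By (B1), for $\rho$ near $\rho_c$ this single current satisfies (B2) for every admissible $W$ with $|\mu(W)-\pi_c|\le2\epsilon_1$. The relation $\chi^{(n)}\simeq e^{(n)}$ is unaffected.

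*Contraction.* Let $\Omega$ be the uniform probability density on the configurations with all $k$ roots empty, so $\|\Omega\|\le K$. Write $W=V+\pi\Omega$ with $\mu(V)=0$, and let $\mathcal V(V,\pi)=\tilde U-\mu(\tilde U)\Omega$.

By (B3), this polynomial map is bounded by some $N=N(m)$ on the complex domain $\|V\|\le k^{1/4}$, $|\pi-\pi_c|\le2\epsilon_1$. By Cauchy's estimate, its derivative in $V$ on the ball $\|V\|\le N$ is at most $N/(k^{1/4}-N)\le1/2$. It is also Lipschitz in $\pi$ for $|\pi-\pi_c|\le\epsilon_1$. So it has a unique fixed point $V(\pi)$ in that ball. This fixed point is Lipschitz in $\pi$, and real for real $\pi$.

Define $\chi^x$ by $W=V(\pi)+\pi\Omega$, with $\pi$ chosen so that $\mu(\chi_\nu)=P_{c,\nu}+xv^r_\nu$ for $\nu=Y,F$. From here on constants may depend on $k$. Property (a) follows from the Lipschitz bound and $Jv^r=v^r$.

For (b), take the trial (15) with $\tilde U$ in place of $U$. It differs from $(\chi^x)^\circ$ by currents of bounded size. Also $\tilde U-W=(\mu(\tilde U)-\pi)\Omega$. This is $O(x^2+|\delta\rho|)$, because $\mathcal G(\mu(\chi^x))-\mu(\chi^x)$ is of that order.

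For (c), let $\pi$ correspond to $x=0$. For $n\ge n_0$,

$$\|V^{(n+1)}-V(\pi)\|\le\tfrac12\|V^{(n)}-V(\pi)\|+K|\pi_n-\pi| .$$

Choosing $n$ large and then $|\delta\rho|$ small makes $\|\chi^{(n)}-\chi^0\|$ arbitrarily small. Finally $\|\chi^{(n)}-e^{(n)}\|_s\le K_n\sqrt s$. ∎

## APPENDIX C: CONTINUOUS TRANSITIONS

Here $m=1$ and $\rho=1/k$.

*Ergodicity.* Let $\mathcal N$ be binomial with parameters $k$ and $Y$. The first equation of (3) is equivalent to $B^k=\mathbb E(\mathcal N-1)_+$. Since $F\le Y$, the second gives $B\le q\,\mathbb E(\mathcal N-1)_+$. So the only solution is zero, and almost surely $e^{(n)}=0$ for some $n$.

The emptying procedure of [5] now applies, by induction on $n$. If $e_Y^{(n)}=0$, finitely many moves empty the root with the parent occupied. If also $e^{(n)}_B=0$, they make it open. If $e_F^{(n)}=0$, they empty it with the parent empty.

Consider a site and one of its children. Empty the other children of the site, and all children of that child, using moves that are legal with occupied parents. The two occupations can now be exchanged, and the preparatory moves can then be undone. An invariant function is thus invariant under all finite permutations. By the Hewitt-Savage law [13] it is constant. This holds for either state of the parent.

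For several independent branches, let $\mathcal S_0$ and $\mathcal S_1$ be the sets on which no root, and at most one root, is occupied. The dynamics restricted to $\mathcal S_0$ is a product of ergodic branches. On $\mathcal S_1$ each branch evolves freely while the other roots are empty. So both restricted dynamics are ergodic.

By the spectral theorem, any $L^2$ function supported on $\mathcal S_j$ is therefore the sum of three functions supported on $\mathcal S_j$: its mean times the uniform density $\Omega_j$, a current, and a remainder of arbitrarily small norm.

*Solution of (27).* Write $\psi=\psi_0+\delta$, where $\psi_0$ is the uniform density on open roots and $\delta$ has mean zero and the same support. For $w=0$ the right side of (27) is a polynomial in $\delta$, has mean one, and is supported on open roots. We choose $w$ so as to simplify its constant and linear terms.

By the decomposition above, the constant term becomes $\psi_0$ plus a small remainder. Each linear term is a function of one branch $i$ times a fixed function of the other $k-1$ branches. There are three kinds.

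1. From $R_B$: the variation of $\chi_F$, which vanishes on occupied roots, times a function of mean zero on $\mathcal S_1$.
2. From $U_Y$, when $i$ does not receive the particle: $\delta$ times a function of mean $(k-1)/k$ on $\mathcal S_1$.
3. From $U_Y$, when $i$ receives it: $\delta^+$ times a function of mean $1/k$ on $\mathcal S_0$.

Removing the currents from the fixed functions preserves the support on open roots. Up to an operator of arbitrarily small norm, the linear term becomes

$$\mathcal L\delta=\frac\rho q(1-\eta)\sum_{i=1}^k\Big[\frac{k-1}k\,\delta_i\otimes\Omega_1+\frac1k\,\delta_i^+\otimes\Omega_0\Big].$$

The $2k$ terms are orthogonal. For equal $i$ their supports are disjoint. For different $i$, the function $\delta$ has zero mean given the state of its root, while $\Omega_0$ and $\Omega_1$ depend only on the roots. For $k-1$ branches, $\mu(\mathcal S_0)=q^{k-1}$ and $\mu(\mathcal S_1)=2q^{k-1}$. Hence

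$$\|\mathcal L\delta\|^2=\frac{k\rho^2}{q^k}\Big[\frac{(k-1)^2}{2k^2}+\frac{q}{\rho k^2}\Big]\|\delta\|^2=\frac{k+1}{2k^2}\Big(1-\frac1k\Big)^{1-k}\|\delta\|^2 .$$

The factor equals $3/4$ for $k=2$, and is at most $2e/9$ for $k\ge3$.

The terms of higher order in $\delta$ are left unchanged. Fix a ball on which their Lipschitz constant is small, and then make the remainders small enough. The resulting map is a contraction of that ball. Its fixed point solves (27). ∎
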